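# Polynomial Hardness and a Sublinear Ratio for Capacitated Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study how well the CAPACITATED SURVIVABLE NETWORK DESIGN problem (CAP-SNDP) can be approximated. Our main result concerns its directed case with unit capacities and requirements in $\{0,1\}$, known as DIRECTED STEINER FOREST. We prove that this problem is NP-hard to approximate within $n^{1/15-\epsilon}$. To our knowledge this is its first polynomial lower bound under $\mathrm{P}\ne\mathrm{NP}$. The bound known since 1999 is $2^{\log^{1-\epsilon}n}$, and it needs a stronger assumption. Our reduction is deterministic and uses neither Label Cover nor the PCP theorem. Polynomial hardness follows for single-source directed CAP-SNDP, for undirected node-connectivity survivable network design, and for minimum distance preservers.

We then turn to undirected graphs with edge capacities. For a graph with $m$ edges and maximum requirement $R$, we give a combinatorial algorithm with ratio $O(m^{3/4}\log^{1/2}(nR))$. This is polynomially better than the trivial ratio $m$ whenever the requirements are polynomially bounded.

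# 1 Introduction

## 1.1 CAPACITATED SURVIVABLE NETWORK DESIGN

We consider the following problem in both directed and undirected graphs.

> CAPACITATED SURVIVABLE NETWORK DESIGN (CAP-SNDP)
>
> *Instance:* A graph $G=(V,E)$, a cost $c_e$ and a capacity $u_e$ for each edge, and a requirement $r_{ij}$ for each pair of distinct nodes. All numbers are non-negative integers.
>
> *Objective:* Find a cheapest $H\subseteq E$ that, for each pair $i,j$ separately, supports an $ij$-flow of value $r_{ij}$.

Throughout, $n=|V|$, $m=|E|$ and $R=\max r_{ij}$.

Hajiaghayi, Khandekar, Kortsarz and Nutov [14] proved a polylogarithmic lower bound for undirected CAP-SNDP, and pointed out that no ratio $o(m)$ was known. Reductions from Label Cover now give hardness $2^{\log^{1-\epsilon}n}$ for the directed, undirected and node-connectivity versions, unless NP has quasi-polynomial algorithms. Two questions remain. Is a polynomial ratio unavoidable? Can the ratio $m$ be improved by a polynomial factor?

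We answer the first question for the directed and node-connectivity versions, and the second for the undirected version with polynomially bounded requirements.

## 1.2 DIRECTED STEINER FOREST

Directed CAP-SNDP with unit capacities and requirements in $\{0,1\}$ is the following classical problem.

> DIRECTED STEINER FOREST (DSF)
>
> *Instance:* A directed graph with arc costs, and node pairs $(s_1,t_1),\dots,(s_K,t_K)$.
>
> *Objective:* Find a cheapest subgraph that contains an $s_it_i$-path for every $i$.

Our main result is the following.

**Theorem 1.1** *For every fixed $\epsilon>0$, it is NP-hard to approximate* DSF *within $n^{1/15-\epsilon}$. This holds for acyclic graphs with costs in $\{0,1\}$ in which all terminals are distinct, no arc enters a source, and no arc leaves a sink.*

DSF admits ratio $O(n^{2/3+\epsilon})$ [2]. So if $\mathrm{P}\neq\mathrm{NP}$, its best polynomial-time ratio is $n^{\Theta(1)}$.

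## 1.3 Single-source, node-connectivity and unit-cost versions

In NODE-CONNECTIVITY SNDP the graph is undirected and the nodes have unit capacities. That is, the solution must contain $r_{ij}$ internally disjoint $ij$-paths. In DISTANCE PRESERVER we are given an undirected unweighted graph and some node pairs. We seek a subgraph with the fewest edges that keeps the distance of every pair.

**Theorem 1.2** *For every fixed $\epsilon>0$, it is NP-hard to approximate*

*(i) single-source directed* CAP-SNDP *with unit capacities within $n^{1/15-\epsilon}$;*

*(ii)* NODE-CONNECTIVITY SNDP *within $n^{1/15-\epsilon}$;*

*(iii)* DSF *with unit costs, and* DISTANCE PRESERVER, *within $n^{1/18-\epsilon}$.*

Part (iii) is proved in Section 2.7. Parts (i) and (ii) follow from Theorem 1.1 by known cost-preserving reductions, which we recall.

- **A single source** [7]. Add a root, a free arc from the root to each $s_i$, and a free arc $s_it_j$ for all $i\ne j$. Give every arc capacity 1, and require flow $K$ from the root to each $t_j$. Such a flow sends one unit through $s_j$, and this unit can reach $t_j$ only along original arcs. Conversely, an $s_jt_j$-path together with the free arcs carries $K$ units.

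- **Node-connectivity** [19]. Take two copies $V',V''$ of $V$. Place a free clique on each copy, and add the free edges $v'v''$. An arc $uv$ becomes the edge $u'v''$, with the same cost. For each pair $(s,t)$, require $n+1$ internally disjoint $s't''$-paths.

  Suppose the chosen arcs contain an $st$-path $P$. Use the route $s',u',v'',t''$ for each arc $uv$ of $P$, and the route $s',v',v'',t''$ for each node $v$ that is not an inner node of $P$, suppressing repeated ends. These $n+1$ routes are internally disjoint.

  Suppose instead that the set $S$ of nodes reachable from $s$ misses $t$. Then the $n$ nodes $\{v'':v\in S\}\cup\{v':v\notin S\}$ separate $s'$ from $t''$.

## 1.4 Undirected CAP-SNDP

For undirected graphs with edge capacities we prove an upper bound. We do not prove polynomial hardness for this version.

**Theorem 1.3** *Undirected* CAP-SNDP *has a deterministic polynomial-time combinatorial algorithm with ratio $O(m^{3/4}\log^{1/2}(nR))$. If only one pair has a positive requirement, the ratio is $O(m^{2/3}\log^{1/3}(2R))$, and the graph may also be directed.*

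## 1.5 Previous work

Dodis and Khanna [11] showed that DSF has no $2^{\log^{1-\epsilon}n}$-approximation unless NP has quasi-polynomial algorithms. This is still the offline bound quoted in recent work on the online problem [16]. Under $\mathrm{P}\ne\mathrm{NP}$, the Label Cover instances of [10] give polylogarithmic hardness, while polynomial hardness would follow from the Projection Games Conjecture [21]. Assuming the Exponential Time Hypothesis, Dinur and Manurangsi [9] obtained hardness $K^{1/4-o(1)}$, on graphs of size superpolynomial in $K$.

For NODE-CONNECTIVITY SNDP, the bound $2^{\log^{1-\epsilon}n}$ is due to Kortsarz, Krauthgamer and Lee [18]. Chakraborty, Chuzhoy and Khanna [6] proved hardness polynomial in $R$.

For undirected CAP-SNDP, Goemans et al. [13] gave ratio $O(\min\{m,R\})$. Carr et al. [3] gave a ratio linear in the size of the largest bond, which may be $\Theta(m)$. Label Cover hardness for a single pair appears in [4] for directed graphs and in [5] for undirected graphs. The other problem left open in [14], a constant ratio for unbalanced point-to-point connection, was recently solved by Zhao and Xiao [24].

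Our reduction borrows two ideas. The first is to charge for the symbols of an encoded witness and recover a short list of candidates from any cheap solution. It goes back at least to Umans [22], and Reed–Solomon encodings also underlie the recent PCP-free hardness results for the closest vector problem (see [12]). The second is to force paths to be straight by convexity. It comes from Behrend [1], and was used in graph constructions by Hesse [15] and by Coppersmith and Elkin [8].

Our algorithm uses the submodular cut function of [14, Section 1.3] and the greedy method for submodular cover [23].

## 1.6 Organization

Section 2 proves Theorem 1.1 and completes the proof of Theorem 1.2. Section 3, which can be read independently, proves Theorem 1.3.

# 2 Hardness of DIRECTED STEINER FOREST (Theorem 1.1)

## 2.1 Preliminaries and notation

We reduce from the NP-complete problem EXACT COVER: given sets $A_1,\dots,A_\ell\subseteq\{0,\dots,d-1\}$, decide whether some of them partition the ground set. By repeating a set we may assume $\ell\ge\max\{d,2\}$. We write $[\ell]=\{1,\dots,\ell\}$.

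Fix a rational $0<\epsilon<1/15$. Choose a prime $q$ with $\ell^C\le q\le2\ell^C$, where $C$ is a sufficiently large integer depending only on $\epsilon$. In particular $\ell\le q^\epsilon$, and $q$ exceeds any constant needed below. Let $\mathbb F=\mathbb F_q$.

In this section a *polynomial* is an element of $\mathbb F[X]$ of degree less than $\ell$. Define
$$a_i=\sum_{j\in A_i}X^j,\qquad b=\sum_{j=0}^{d-1}X^j,\qquad f_i^w=\sum_{j=1}^{i}w_ja_j\quad\text{for } w\in\{0,1\}^\ell,\ 0\le i\le \ell .$$
Since $q>\ell$, the vector $w$ describes an exact cover if and only if $f^w_\ell=b$.

We need two classical tools. The first is Behrend's construction.

**Lemma 2.1** *In time polynomial in $q$ one can find $B\subseteq\mathbb F$ with $|B|\ge q^{1-\epsilon/2}$ and the following property. If $x,x_1,\dots,x_{2\ell-1}\in B$ and $\sum_j x_j=(2\ell-1)x$, then every $x_j$ equals $x$.*

*Proof:* Let $D=\lceil8/\epsilon\rceil$ and $r=\lfloor q^{1/D}/(2\ell)\rfloor\ge q^{1/D}/(4\ell)$. The vectors in $\{0,\dots,r-1\}^D$ have at most $Dr^2$ different squared lengths. So some sphere centered at the origin contains at least
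$$\frac{r^{D-2}}{D}\ \ge\ \frac{q^{1-\epsilon/4}}{D(4\ell)^D}\ \ge\ q^{1-\epsilon/2}$$
of them. Let $B$ consist of these vectors, read as numerals in base $2\ell r$.

Adding $2\ell-1$ such numerals causes no carry and gives an integer below $(2\ell r)^D\le q$. Hence the equation in $\mathbb F$ also holds for the digit vectors. An average of points of a sphere lies on the sphere only if all the points coincide. ∎

The second tool is a special case of Weil's bound [20, Theorem 5.38]. Write $e(x)=\exp(2\pi\sqrt{-1}\,x/q)$.

**Lemma 2.2** *For a prime $q>4$ and nonzero $(h_1,h_2,h_3,h_4)\in\mathbb F^4$,*
$$\Big|\sum_{x\in\mathbb F}e(h_1x+h_2x^2+h_3x^3+h_4x^4)\Big|\le3\sqrt q .$$

## 2.2 Intuition

Fix two points $p,p'\in\mathbb F$. Suppose we choose $w_1,w_2,\dots$ in order and remember only the values of the partial sum at $p$ and $p'$. Reaching $(b(p),b(p'))$ is then a path problem with $q^2$ states per step. An exact cover solves all these path problems at once, using only one value per point at each step. We therefore charge for pairs (point, value). Three more ingredients are needed.

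- A path that pays for the value at $p$ must still remember the value at $p'$. So each priced arc has many copies, indexed by the other value plus a shift. The intended solution buys all the copies. The shift varies with the demand pair, which keeps a cheap solution from buying only the copies it needs.

- Paths of different demand pairs share arcs, so a path could leave along another pair's route. We prevent this with a tag that advances in a direction taken from $B\times B$.

- In a cheap solution, only a few polynomials have a large share of their arcs bought. If there is no exact cover, every path must at some step move from such a polynomial to one with a small share. There are few possible destinations. Each serves a fraction of the pairs that is roughly the *square* of its share, and this is not enough.

## 2.3 The construction

**Tolls.** The graph has $2\ell$ layers. Each layer contains one *toll* for every tuple
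$$(p,\alpha,\kappa,z)\in\mathbb F\times\mathbb F\times\mathbb F\times\mathbb F^2 .$$
A toll is an arc of cost 1 with two endnodes of its own. We call $p$ its *point* and $z=(z_1,z_2)$ its *tag*. Within a layer we identify tolls with their tuples.

All other arcs cost 0 and are called *links*. A link enters a toll at its tail and leaves a toll from its head.

**Triples.** A *triple* is $\tau=(p,y,v)$ with $p\in\mathbb F$ and $y,v\in\mathbb F^2$. There are $q^5$ triples. We call $v=(v_1,v_2)$ the *direction* of $\tau$, and set
$$p'=p+v_1^2,\qquad\sigma=v_2-v_1^4,\qquad\sigma'=\sigma+v_1^3 .$$
For every *state* $(\alpha,\beta)\in\mathbb F^2$, the triple names one toll $N_j^\tau(\alpha,\beta)$ in each layer $j$:
$$N_j^\tau(\alpha,\beta)=\begin{cases}(p,\ \alpha,\ \beta+\sigma,\ y+jv)&\text{if $j$ is odd,}\\[2pt](p',\ \beta,\ \alpha+\sigma',\ y+jv)&\text{if $j$ is even.}\end{cases}\tag{1}$$
For fixed $\tau$ and $j$, different states give different tolls.

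**Demands.** A triple is a *demand* if $v\in B\times B$. There are $q^3|B|^2\ge q^{5-\epsilon}$ demands. Each demand $\tau$ has two new nodes $s_\tau,t_\tau$, which form a pair of the DSF instance. It creates the following links, for all states $(\alpha,\beta)$ and all $\omega\in\{0,1\}$:

1. from $s_\tau$ to $N_1^\tau(\omega a_1(p),\,\omega a_1(p'))$;
2. from $N^\tau_{2i-1}(\alpha,\beta)$ to $N^\tau_{2i}(\alpha,\beta)$, for $1\le i\le\ell$;
3. from $N^\tau_{2i-2}(\alpha,\beta)$ to $N^\tau_{2i-1}(\alpha+\omega a_i(p),\,\beta+\omega a_i(p'))$, for $2\le i\le\ell$;
4. from $N^\tau_{2\ell}(b(p),b(p'))$ to $t_\tau$.

The graph can be built in polynomial time and has the form stated in Theorem 1.1. Its number of nodes is
$$n\le4\ell q^5+2q^5\le q^{5+2\epsilon}.\tag{2}$$

For a polynomial $f$, write
$$N_j^\tau[f]=N_j^\tau(f(p),f(p')),\qquad W_f=\{(p,\alpha,\kappa,z):\alpha=f(p)\}.$$
By (1), $N_j^\tau[f]\in W_f$ for all $\tau$ and $j$. Distinct polynomials agree on fewer than $\ell$ points, so
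$$|W_f|=q^4,\qquad |W_f\cap W_{f'}|\le\ell q^3\quad\text{for }f\ne f'.\tag{3}$$

**Lemma 2.3** *If an exact cover exists, the DSF instance has a solution of cost at most $2\ell q^4$.*

*Proof:* Let $f_\ell^w=b$. Buy all links. For each $i$, buy the tolls of $W_{f_i^w}$ in layers $2i-1$ and $2i$. A demand $\tau$ is then connected through the tolls $N^\tau_{2i-1}[f_i^w]$ and $N^\tau_{2i}[f_i^w]$, for $i=1,\dots,\ell$. ∎

## 2.4 Paths cannot change demands

**Lemma 2.4** *Let $\tau$ be a demand and let $P$ be any $s_\tau t_\tau$-path in the graph. There is $w\in\{0,1\}^\ell$ such that, for every $i\in[\ell]$, the tolls of $P$ in layers $2i-1$ and $2i$ are $N^\tau_{2i-1}[f_i^w]$ and $N^\tau_{2i}[f_i^w]$. Moreover, the last two tolls of $P$ lie in $W_b$.*

*Proof:* Let $\tau=(p,y,v)$. The path uses one toll in each layer. Its first tag is $y+v$ and its last tag is $y+2\ell v$.

A link between two tolls increases the tag by the direction of a demand that created it. So the $2\ell-1$ increments along $P$ lie in $B\times B$ and sum to $(2\ell-1)v$. By Lemma 2.1, applied to each coordinate, all of them equal $v$.

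We show by induction along $P$ that each of its links was created by $\tau$. This is clear for the first and the last link. Suppose the link entering layer $j<2\ell$ was created by $\tau$, and let $\bar\tau=(\bar p,\bar y,\bar v)$ be a demand that created the next link. We know that $\bar v=v$. The toll in layer $j$ has the form (1) for both $\tau$ and $\bar\tau$. Comparing tags gives $\bar y=y$, and comparing points gives $\bar p=p$. Thus $\bar\tau=\tau$.

Each toll of $P$ therefore has a unique state with respect to $\tau$, and consecutive states obey rules 1–3. Let $w_i$ be a value of $\omega$ that produces the link entering layer $2i-1$. The state in layers $2i-1$ and $2i$ is then $(f_i^w(p),f_i^w(p'))$. By rule 4, the state in the last two layers is $(b(p),b(p'))$. ∎

## 2.5 Consecutive tolls are nearly independent

The next lemma is the reason for our choice of $p'$, $\sigma$ and $\sigma'$. It concerns all triples, including those that are not demands.

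**Lemma 2.5** *Fix $i\in[\ell]$, a polynomial $f$, and sets $A,A'\subseteq W_f$. Let $\mu=(|A|+|A'|)/(2q^4)$. For a uniformly random triple $\tau$,*
$$\Pr\big[N^\tau_{2i-1}[f]\in A\ \text{ and }\ N^\tau_{2i}[f]\in A'\big]\ \le\ \mu^2+\frac{3\mu}{\sqrt q}.$$

*Proof:* Define $\Phi,\Psi:W_f\to\mathbb F^4$ by
$$\Phi(p,\alpha,\kappa,z)=(z_1,\ p,\ \kappa+\alpha,\ z_2+\kappa),\qquad\Psi(p,\alpha,\kappa,z)=(z_1,\ p,\ \kappa+\alpha,\ z_2+\alpha).$$
Both are bijections: from the image we recover $p$, then $\alpha=f(p)$, then $\kappa$, and finally $z$.

Let $U=N^\tau_{2i-1}[f]$ and $U'=N^\tau_{2i}[f]$. With $\alpha=f(p)$, $\beta=f(p')$ and $z=y+(2i-1)v$, we have
$$\begin{aligned}\Phi(U)&=(z_1,\ p,\ \alpha+\beta+\sigma,\ z_2+\beta+\sigma),\\ \Psi(U')&=(z_1+v_1,\ p',\ \alpha+\beta+\sigma',\ z_2+v_2+\beta).\end{aligned}$$
Hence
$$\Psi(U')=\Phi(U)+(v_1,v_1^2,v_1^3,v_1^4).\tag{4}$$

For fixed $v_1$, the map $(p,y,v_2)\mapsto U$ is a bijection from $\mathbb F^4$ to $W_f$. Indeed, $U$ determines $p$, and hence $p'$ and $\beta$. Its third entry then determines $\sigma$ and so $v_2$, and its tag determines $y$. It follows that $\Phi(U)$ is uniform in $\mathbb F^4$ and independent of $v_1$.

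Let $\varphi$ and $\psi$ be the indicator functions of $\Phi(A)$ and $\Psi(A')$. Their means are $\nu=|A|/q^4$ and $\nu'=|A'|/q^4$. Write $\hat\varphi(h)=\mathbb E_{\xi\in\mathbb F^4}[\varphi(\xi)e(-\langle h,\xi\rangle)]$, and likewise for $\psi$. By (4), the probability in the lemma equals
$$\sum_{h\in\mathbb F^4}\overline{\hat\varphi(h)}\ \hat\psi(h)\ \mathbb E_{v_1}\big[e(h_1v_1+h_2v_1^2+h_3v_1^3+h_4v_1^4)\big].$$
The term $h=0$ is $\nu\nu'$. By Lemma 2.2, the Cauchy–Schwarz inequality and Parseval's identity, the other terms have total absolute value at most $3\sqrt{\nu\nu'}/\sqrt q$. Finally, $\sqrt{\nu\nu'}\le\mu$. ∎

## 2.6 Without an exact cover, every solution is expensive

Set
$$T=q^{1/3-3\epsilon},\qquad L=\lceil q^{2/3-2\epsilon}\rceil,\qquad\theta=2q^{-1/3-\epsilon}.$$
Since $\ell\le q^\epsilon$ and $q$ is large,
$$L\theta\ge2T,\qquad\frac{L^2\ell}{2q}\le T,\qquad\frac{\ell}{q}\le\theta,\qquad\frac3{\sqrt q}\le\theta.\tag{5}$$

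**Lemma 2.6** *If no exact cover exists, every feasible solution costs more than $2Tq^4$.*

*Proof:* Suppose some feasible solution costs at most $2Tq^4$. Choose in it one path for each demand. Let $H_j$ be the set of tolls in layer $j$ that these paths use. For $i\in[\ell]$ and a polynomial $f$, define
$$\mu_i(f)=\frac{|H_{2i-1}\cap W_f|+|H_{2i}\cap W_f|}{2q^4}.$$
Let $\mathcal Y_i=\{f:\mu_i(f)>\theta\}$ for $i\in[\ell]$, and let $\mathcal Y_0=\{0\}$.

*The sets $\mathcal Y_i$ are small.* Suppose $i\ge1$ and $\mathcal Y_i$ has a subset $\mathcal Y$ of size $L$. By inclusion–exclusion and (3), every layer $j$ satisfies
$$\sum_{f\in\mathcal Y}|H_j\cap W_f|\le|H_j|+\binom L2\ell q^3 .$$
Add these inequalities for $j=2i-1$ and $j=2i$, and divide by $2q^4$. With (5) this gives
$$2T\le L\theta<\sum_{f\in\mathcal Y}\mu_i(f)\le T+\frac{L^2\ell}{2q}\le2T,$$
which is impossible. So $|\mathcal Y_i|\le L$ for all $0\le i\le\ell$.

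*Every path leaves these sets.* For $i\in[\ell]$, let
$$\mathcal X_i=\{f+\omega a_i:\ f\in\mathcal Y_{i-1},\ \omega\in\{0,1\}\}\setminus\mathcal Y_i .$$
Then $|\mathcal X_i|\le2L$, and $\mu_i(f)\le\theta$ for each $f\in\mathcal X_i$.

Fix a demand $\tau$, and let $w$ be given by Lemma 2.4 for its path. There is no exact cover, so $f_\ell^w\ne b$. Lemma 2.4 also shows that $H_{2\ell-1}$ and $H_{2\ell}$ are contained in $W_b$. By (3) and (5), $\mu_\ell(f_\ell^w)\le\ell/q\le\theta$.

Thus $f_0^w\in\mathcal Y_0$ but $f_\ell^w\notin\mathcal Y_\ell$. For the least $i$ with $f_i^w\notin\mathcal Y_i$ we have $f_i^w\in\mathcal X_i$. So for every demand $\tau$ there are $i\in[\ell]$ and $f\in\mathcal X_i$ such that
$$N^\tau_{2i-1}[f]\in H_{2i-1}\quad\text{and}\quad N^\tau_{2i}[f]\in H_{2i}.\tag{6}$$

*Too few triples satisfy (6).* Fix $i$ and $f\in\mathcal X_i$. Apply Lemma 2.5 with $A=H_{2i-1}\cap W_f$ and $A'=H_{2i}\cap W_f$. At most $(\theta^2+3\theta/\sqrt q)\,q^5\le2\theta^2q^5$ triples satisfy (6) for this choice. Summing over $i$ and $f$, the number of demands is at most
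$$\ell\cdot2L\cdot2\theta^2q^5\ \le\ q^\epsilon\cdot4q^{2/3-2\epsilon}\cdot8q^{-2/3-2\epsilon}\cdot q^5\ =\ 32\,q^{5-3\epsilon}.$$
But there are at least $q^{5-\epsilon}$ demands. This is a contradiction, since $q^{2\epsilon}>32$. ∎

## 2.7 Putting things together

By (2),
$$n^{1/15-\epsilon}\le q^{(5+2\epsilon)(1/15-\epsilon)}\le q^{1/3-4\epsilon}\le T/\ell .$$
Suppose DSF has a polynomial-time algorithm with ratio $n^{1/15-\epsilon}$. Given an instance of EXACT COVER, build the graph above. If some $t_\tau$ is not reachable from $s_\tau$, then no exact cover exists, by Lemma 2.3. Otherwise run the algorithm. By Lemmas 2.3 and 2.6, its output costs at most $2Tq^4$ exactly when an exact cover exists. This proves Theorem 1.1.

For Theorem 1.2(iii), replace each toll by a path of $q$ arcs and give every arc cost 1. The new graph has $O(q^{6+\epsilon})$ nodes.

If an exact cover exists, the paths in Lemma 2.3 use at most $2\ell q^5$ arcs inside tolls and at most $(2\ell+1)q^5$ links. Their total cost is at most $5\ell q^5$. Otherwise every solution contains more than $2Tq^4$ complete tolls, and costs more than $2Tq^5$. The gap is $\Omega(q^{1/3-4\epsilon})$. As $\epsilon\to0$, its exponent in terms of the number of nodes tends to $1/18$.

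Finally, the nodes of the new graph lie in levels. Every arc advances one level, the sources are in the first level, and the sinks are in the last. So in a feasible instance, the shortest $s_\tau t_\tau$-paths of the underlying undirected graph are exactly the directed $s_\tau t_\tau$-paths. The same gap therefore holds for DISTANCE PRESERVER.

# 3 Approximating undirected CAP-SNDP (Theorem 1.3)

## 3.1 Preliminaries and notation

Assume the instance is feasible and $R\ge1$, and let $\mathrm{opt}$ be the optimal cost. The algorithm grows an edge set $H$.

For $S\subseteq V$, let $d(S)$ be the total capacity of the edges of $H$ with exactly one end in $S$. Let $r(S)=\max\{r_{ij}:i\in S,\ j\notin S\}$, with $r(\emptyset)=r(V)=0$. The *deficiency* of $S$ is $g(S)=r(S)-d(S)$, and $S$ is *deficient* if $g(S)>0$. The set $H$ is feasible exactly when no set is deficient.

The function $g$ is symmetric. The function $r$ is weakly supermodular, and $d$ is both submodular and posimodular (see [13, 17]). Consequently, for all $S,S'\subseteq V$,
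$$g(S)+g(S')\le\max\{g(S\cap S')+g(S\cup S'),\ \ g(S\setminus S')+g(S'\setminus S)\}.\tag{7}$$
We can maximize $g$ over the sets that contain some given nodes and avoid others. This takes one minimum cut computation for each ordered pair $i,j$.

Let $k\ge1$ be an integer, chosen in Section 3.4. By trying $M=0,1,2,4,\dots$, we may assume that we know $M$ with $\mathrm{opt}\le M\le2\,\mathrm{opt}$. Initially $H$ consists of all edges of cost at most $M/k$. They cost at most $2m\cdot\mathrm{opt}/k$ in total.

Fix an optimal solution. Let $O$ be its set of edges of cost more than $M/k$, and let $Z$ be the set of their ends. Then $|O|\le k-1$ and $|Z|\le2k-2$. Also $H\cup O$ is feasible at all times.

## 3.2 Finding a small transversal

A *transversal* is a set of nodes that meets every deficient set. The set $Z$ is a transversal, because some edge of $O$ leaves each deficient set.

**Lemma 3.1** *A transversal of size $O(k\log(nR))$ can be found in polynomial time.*

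*Proof:* For an ordered pair $i,j$, attach to $(V,H)$ a new node $i^*$, joined to $i$ by an edge of capacity $r_{ij}$. Let $F_{ij}(Y)$ be the minimum capacity of a cut separating $i^*$ from $Y\cup\{j\}$.

The function $F_{ij}$ is non-decreasing. It is also submodular. Indeed, let $S$ and $S'$ be the $i^*$-sides of minimum cuts for $Y$ and $Y'$. Then $S\cap S'$ is a cut for $Y\cup Y'$ and $S\cup S'$ is a cut for $Y\cap Y'$, and cut capacity is submodular.

Let $F=\sum_{i,j}F_{ij}$. Then $F(V)=\sum r_{ij}\le n^2R$, and $F(Y)=F(V)$ exactly when $Y$ is a transversal. Start from $Y=\emptyset$ and repeatedly add a node that increases $F$ the most. Since $F(Z)=F(V)$, each step multiplies the integer $F(V)-F(Y)$ by at most $1-1/(2k)$. ∎

## 3.3 The augmentation algorithm

The algorithm removes nodes from the transversal one at a time. Before removing a node, it repairs the deficient sets that contain no other node of the transversal.

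> Algorithm `Shrink-Transversal`:
>
> 1. **Initialize:** Let $H=\{e:c_e\le M/k\}$. Compute $Y$ by Lemma 3.1.
> 2. **While** $|Y|\ge2$ **do:**
>
>    (a) Choose distinct $y,y'\in Y$. Let $\mathcal C=\{S:S\cap Y=\{y\}\}$.
>
>    (b) **While** $D:=\max_{S\in\mathcal C}g(S)$ is positive **do:**
>    - Let $\Delta=D/(2k^2)$. Call $S\in\mathcal C$ *critical* if $g(S)>D-\Delta$.
>    - Build a digraph $\Gamma$ on $V$. It has a *free arc* $ab$ of length 0 whenever no critical set contains $a$ and misses $b$. It also has both orientations of each edge $e\notin H$ with $u_e\ge\Delta$, each of length $c_e$.
>    - Find a shortest $yy'$-path in $\Gamma$. Add the edges of $G$ that it uses to $H$. If there is no such path, discard this value of $M$.
>
>    (c) Remove $y$ from $Y$.
> 3. **Return** $H$.

Adding edges never increases a deficiency. At step (c), no set in $\mathcal C$ is deficient. Hence $Y$ is always a transversal. The complement of a deficient set is deficient, so no deficient set remains once $|Y|\le1$. The output is therefore feasible.

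**Lemma 3.2** *Each execution of step (b) has $O(k^2\log(2R))$ iterations.*

*Proof:* A critical set contains $y$ and misses $y'$, so the chosen path leaves it. It cannot leave along a free arc. Thus every critical set gains capacity at least $\Delta$, and $D$ drops to at most $(1-1/(2k^2))D$. The lemma follows because $D$ is an integer that starts at no more than $R$. ∎

**Lemma 3.3** *If $M\ge\mathrm{opt}$, then in every iteration $\Gamma$ has a $yy'$-path of length at most $\mathrm{opt}$.*

*Proof:* It suffices to find a path that uses only free arcs and edges of $O\setminus H$. Suppose there is none.

Let $A$ be the set of nodes of $Z\cup\{y,y'\}$ that are reachable from $y$ along such arcs of $\Gamma$. Let $A'$ be the set of its other nodes. Then $y\in A$, $y'\in A'$ and $|A||A'|\le k^2$. For $a\in A$ and $b\in A'$ there is no free arc $ab$. So some critical set $S_{ab}$ contains $a$ and misses $b$.

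The family $\mathcal C$ is closed under union and intersection, and the *slack* $\eta(S)=D-g(S)$ is non-negative on it. Take $S,S'\in\mathcal C$ with $\eta(S)+\eta(S')<2D$, so that $g(S)+g(S')>0$. The sets $S\setminus S'$ and $S'\setminus S$ miss $Y$, so they are not deficient. By (7),
$$\eta(S\cap S')+\eta(S\cup S')\le\eta(S)+\eta(S').\tag{8}$$
In particular, each of $S\cap S'$ and $S\cup S'$ has slack at most $\eta(S)+\eta(S')$.

The slacks of all the sets $S_{ab}$ sum to less than $k^2\Delta=D/2$. Applying (8) repeatedly, we find that
$$S^*=\bigcup_{a\in A}\ \bigcap_{b\in A'}S_{ab}$$
has slack less than $D/2$. That is, $g(S^*)>D/2$.

The set $S^*$ contains $A$ and misses $A'$. So every edge of $O\setminus H$ that leaves $S^*$ joins $A$ to $A'$. By the definition of $A$, such an edge has capacity less than $\Delta$. Together these edges have capacity at most $k\Delta\le D/2$. Then $S^*$ is still deficient for $H\cup O$, a contradiction. ∎

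## 3.4 Putting things together

Lemma 3.2 holds for every value of $M$, so the running time is polynomial. We return the cheapest solution found over all values of $M$.

Let $\Lambda=\log_2(nR)$. By Lemmas 3.1–3.3, the ratio is $O(m/k+k^3\Lambda^2)$. Choose $k=\lceil(m/\Lambda^2)^{1/4}\rceil$. If $m>\Lambda^2$, the ratio is $O(m^{3/4}\Lambda^{1/2})$. Otherwise $k=1$, so $O$ is empty and the initial set $H$ is feasible. The ratio is then at most $2m\le2m^{3/4}\Lambda^{1/2}$.

For a single pair $s,t$, start with $Y=\{s,t\}$ and take $y=s$, $y'=t$. Step (b) is executed once, so the ratio is $O(m/k+k^2\log(2R))$. The choice $k=\lceil(m/\log_2(2R))^{1/3}\rceil$ gives $O(m^{2/3}\log^{1/3}(2R))$, with the case $k=1$ handled as before.

If the graph is directed and has a single pair, let $d(S)$ count only the arcs leaving $S$, and keep the direction of each arc in $\Gamma$. On $\mathcal C$ we have $g=R-d$, so (8) follows directly from the submodularity of $d$. The proofs of Lemmas 3.2 and 3.3 are otherwise unchanged. When step (b) ends, every $st$-cut has capacity at least $R$. This proves Theorem 1.3.

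# 4 Conclusions

Unless $\mathrm{P}=\mathrm{NP}$, a polynomial ratio is unavoidable for DIRECTED STEINER FOREST, directed CAP-SNDP and NODE-CONNECTIVITY SNDP. The best exponent for DSF lies between $1/15$ and $2/3$, and determining it is open.

It also remains open whether undirected CAP-SNDP is NP-hard to approximate within a polynomial factor. Lemma 2.4 relies on each source being matched to its own sink. A single flow cannot enforce this in our graph, because paths that meet may exchange their continuations. On the algorithmic side, it would be interesting to remove the dependence on $R$ from Theorem 1.3.
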